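# Principal curves and Besicovitch's density problem in metric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every metric space, a set of finite length whose lower density exceeds $\psi/2=0.66235\ldots$ almost everywhere is countably rectifiable. Here $\psi$ is the real root of $\psi^3=\psi+1$. The best previous threshold for general metric spaces, $0.72655\ldots$, comes from the method of Preiss and Tišer, and the finite hierarchy of min-max problems that refines their method is known to stop at that value.

For spaces that embed isometrically in $L^1$ we obtain the threshold $1/2$ conjectured by Besicovitch. This determines the optimal constant in $L^p$ for $1\le p\le2$, and extends the recent theorem of Wang and Zhao for Hilbert spaces. Both results follow from one length-penalized fitting problem, similar in form to that of principal curves in metric spaces.

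## 1. Introduction

A rectifiable curve has, near almost every one of its points, as much length as a straight line. Besicovitch [1, 2] asked how small a fraction of this amount forces a set of finite length to be made of curves. The question involves only distances, and Preiss and Tišer [13] posed it in an arbitrary metric space.

More precisely, let $(X,d)$ be a metric space, with open balls $B(x,r)$ and one-dimensional Hausdorff measure $\mathcal H^1$. For a Borel set $E$ with $\mathcal H^1(E)<\infty$, the *lower density* is
$$\Theta_*(E,x):=\liminf_{r\to0}\frac{\mathcal H^1(E\cap B(x,r))}{2r}.$$
The set $E$ is *countably rectifiable* if, up to an $\mathcal H^1$-null set, it is covered by countably many Lipschitz images of subsets of $\mathbb R$. Let $\sigma(X)$ be the infimum of the numbers $\sigma$ for which every such $E$ with $\Theta_*(E,\cdot)>\sigma$ almost everywhere on $E$ is countably rectifiable. An example of Besicovitch and Dickinson [2, 6] shows that $\sigma(\mathbb R^2)\ge1/2$. The problem is to bound $\sigma(X)$ from above.

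To do so one must produce a curve, given only that there is a lot of mass near each point. This resembles the task of fitting a *principal curve* to a data distribution. Warren, Afanassiev, Kobayashi, Kim and Schiebinger [16] showed how to carry out such a fit in a general compact metric space. They minimize
$$\text{Fit}+\beta\,\text{Length}$$
over finitely many knots and their Voronoi cells, bound the length of a minimizer by comparison with a simple competitor, and pass to a limiting curve. We state our argument for the density problem in a similar form, with a different fitting term.

### 1.1. Contributions and overview

Our main result needs no assumption on the ambient space.

**Theorem 1.1 (General metric spaces).** *Let $\psi=1.32471\ldots$ be the real root of $\psi^3=\psi+1$. For every metric space $X$,*
$$\sigma(X)\le\psi/2=0.66235\ldots<2/3 .$$

We do not determine $\sup_X\sigma(X)$, and we do not claim that $\psi/2$ is optimal. For a large class of spaces, however, the same argument gives the exact answer. Say that $X$ has *$\ell^1$-distortion at most $\kappa$* if each finite $N\subset X$ admits a map $\iota:N\to\mathbb R^m$, for some $m$, with
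$$d(x,y)/\kappa\le\|\iota(x)-\iota(y)\|_1\le d(x,y)\qquad(x,y\in N).\tag{1}$$

**Theorem 1.2 (Spaces close to $L^1$).** *If $X$ has $\ell^1$-distortion at most $\kappa$, then $\sigma(X)\le\kappa/2$. In particular, $\sigma(L^p[0,1])=1/2$ for $1\le p\le2$, and $\sigma(X)\le1/2$ for every two-dimensional normed space $X$.*

In Section 2 we set up the penalized problem on a finite metric space, and show that its minimizers yield a short spanning tree whenever the fitting term satisfies a merging inequality (Proposition 2.5). We then discretize a measure with large lower density (Lemma 2.6) and pass to the limit (Theorem 2.7).

In Section 3 we verify the merging inequality for two fitting terms: the diameter, in any metric space (Proposition 3.1), and the size of a bounding box, in $\ell^1$ (Proposition 3.2). In Section 4 we deduce a rectifiability criterion for general measures (Theorem 4.1), which contains the two theorems above. The proofs are in the Appendix.

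### 1.2. Related work

**Comparison to earlier bounds in metric spaces.** Besicovitch [2] proved $\sigma(\mathbb R^2)\le3/4$. Preiss and Tišer [13] proved $\sigma(X)\le(2+\sqrt{46})/12=0.73186\ldots$ for every $X$. Schechter [14] optimized their computation, and De Lellis, Glaudo, Massaccesi and Vittone [4] proved the resulting bound $0.72655\ldots$ in every metric space. To our knowledge, this is the best general bound before Theorem 1.1.

The authors of [4] also introduced a hierarchy of finite min-max problems. With computer assistance it gives $\sigma(\mathbb R^2)\le0.7$. They exhibited a metric space in which no level of the hierarchy goes below $0.72655\ldots$.

These arguments examine a single gap in the set. Ours selects, through a global minimization, a family of pieces that is attached to the rest of the set through one piece. We retain two local ideas from this literature. The first is Besicovitch's use of two disjoint balls. The second, due to Preiss and Tišer, is that a set of large mass contains two distant points, at which further balls can be placed.

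**Comparison to work on the constant $1/2$.** Farag [7] obtained the threshold $1/2$ under a flatness hypothesis. Wang and Zhao [15] recently proved $\sigma(H)\le1/2$ for every Hilbert space $H$, which settles Besicovitch's conjecture in the plane. Their proof is built on Gaussian width and partitions of compact sets. Priority for treating the density problem through partitions and a width functional is therefore theirs, and Proposition 3.2 should be read as an $\ell^1$ counterpart of that idea. A general metric space need not have a comparable width. The main new ingredient here is Proposition 3.1, which works with the diameter alone.

**Comparison to work on principal curves.** Principal curves are due to Hastie and Stuetzle [9]. Length constraints and penalties were studied in [10, 12], and a metric-space formulation is given in [16]. There the fit is a mean squared distance. We need a fit that scales like a length, so that a single value of $\beta$ works at every scale. We also measure length by spanning trees, which differ from tours by at most a factor of two.

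## 2. Principal curves through finite metric spaces

Let $N$ be a finite metric space, let $\mathcal V$ be a partition of $N$, and fix $r_*>0$ and $\theta\in[1/2,1)$. A *cell* is a nonempty union of members of $\mathcal V$. A cell is *small* if its diameter is at most $r_*$, and *large* otherwise.

For $G\subset N$, let $L(G)$ be the minimal length of a spanning tree on $G$. Thus $\operatorname{diam}G\le L(G)$. The *depth* of a point $x$ in $G$ is
$$e_G(x):=\operatorname{dist}(x,N\setminus G),$$
which is $+\infty$ if $G=N$. We drop the subscript when the cell is clear.

**Definition 2.1.** A cell $G$ of diameter $D$ is *$\theta$-shallow* if $D>0$ and, for all $x,u\in G$:

- (S1) $e(x)\le\theta D$;
- (S2) if $d(x,u)>\theta D$, then $e(x)+e(u)\le\theta D$;
- (S3) if $d(x,u)>\theta^2D$, then $e(x)+e(u)\le(\theta+\theta^2)D$.

Until Section 2.1, and again in Section 3, we assume that every small cell is $\theta$-shallow. For a small cell $G$ and $x\in G$, fix a point $x'\in N\setminus G$ with $d(x,x')=e_G(x)$. An *exit rule* assigns to each small cell a nonempty set
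$$T(G)\subset\{x':x\in G\},$$
whose elements are the *exits* of $G$. Given a partition of $N$ into cells, we draw an arrow $G\to H$ when $G$ is small and has an exit in $H$.

**Definition 2.2.** A *pendant pair* $(\mathcal A,R)$ of a partition consists of a nonempty family $\mathcal A$ of its small cells and one further cell $R\notin\mathcal A$, such that
$$T(G)\subset U:=R\cup\bigcup\mathcal A\qquad\text{for every }G\in\mathcal A.$$
The pair is *minimal* if no pendant pair of the same partition has fewer cells in $\mathcal A$.

Minimal pendant pairs are a directed analogue of the end blocks of a graph. In particular, no single cell disconnects them.

**Lemma 2.3.** *Let $(\mathcal A,R)$ be a minimal pendant pair.*

1. *If $\mathcal B\subset\mathcal A$ has at least two members, then at least two members of $\mathcal B$ have an exit outside $\bigcup\mathcal B$.*
2. *Every $G\in\mathcal A$ is joined to $R$ by a chain of arrows. The chain can be chosen to avoid any prescribed $G_0\in\mathcal A\setminus\{G\}$.*

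**Definition 2.4.** Let $\eta>0$. A function $\Phi$ on cells is an *$\eta$-fit* for an exit rule if $0\le\Phi\le L$ and, for every minimal pendant pair of every partition into cells,
$$\Phi(U)\le\Phi(R)+\sum_{G\in\mathcal A}\big(\Phi(G)-\eta\operatorname{diam}G\big).\tag{2}$$

We minimize the following objective over partitions $\mathcal G$ of $N$ into cells:
$$\mathrm{PPC}(\mathcal G):=\sum_{G\in\mathcal G}\Phi(G)+\beta\sum_{G\in\mathcal G}L(G).\tag{3}$$
The merging inequality (2) says that uniting a minimal pendant pair improves the fit. For small $\beta$, the improvement pays for the edges that join its cells.

**Proposition 2.5 (Length bound).** *Let $\Phi$ be an $\eta$-fit and let $\beta=\eta/2$. Then a minimizer of (3) has no pendant pair, and*
$$L(N)\le\Big(2+\frac{\operatorname{diam}N}{r_*}\Big)\Big(1+\frac2\eta\Big)\sum_{V\in\mathcal V}L(V).$$

### 2.1. Discretization and passage to the limit

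Let $\mu$ be a finite Borel measure on a metric space $X$, and let $c>1$ and $r_0>0$. Let $F=F(\mu,c,r_0)$ be the set of points $x$ such that
$$\mu(B(x,r))\ge cr\quad\text{for }0<r\le r_0,\tag{4}$$
$$\mu(A)\le\operatorname{diam}A\quad\text{for all Borel }A\ni x\text{ with }\operatorname{diam}A<r_0.\tag{5}$$
Both conditions pass to limits of points, so $F$ is closed. Since $\mu$ is finite, (4) shows that $F$ is totally bounded. For $\tau>0$ and $0<r_1<r_0/2$, put
$$K(\tau,r_1):=\{x\in F:\ \mu(B(x,r)\setminus F)\le\tau r\ \text{ for }0<r\le r_1\}.$$

**Lemma 2.6 (Discretization).** *Let $\theta\in[1/2,1)$ satisfy $c\theta>1$. There is $\tau>0$, depending only on $c$ and $\theta$, with the following property. Let $K=K(\tau,r_1)$ be nonempty, and put $r_*=r_1/3$. Then there is $C<\infty$ such that, for every $0<\delta\le\min\{1,r_1\}$, some finite set $N_\delta\subset F$ with a partition $\mathcal V_\delta$ satisfies:*

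1. *every point of $K$ is within $\delta$ of $N_\delta$;*
2. *$\sum_{V\in\mathcal V_\delta}L(V)\le C$;*
3. *every small cell is $\theta$-shallow.*

**Theorem 2.7 (Discrete to continuum).** *In the setting of Lemma 2.6, suppose that each $(N_\delta,\mathcal V_\delta)$ admits an exit rule and an $\eta$-fit, with $\eta>0$ independent of $\delta$. Then $K$ is a Lipschitz image of a subset of $[0,1]$.*

The proofs for this section are in Appendix A.1.

## 3. Two fitting terms

We first consider an arbitrary finite metric space, and let every point of a small cell contribute an exit.

**Proposition 3.1 (Diameter).** *Suppose that $\theta^2+\theta^3<1$, and take $T(G)=\{x':x\in G\}$. Then $\Phi=\operatorname{diam}$ is an $\eta$-fit, with $\eta>0$ depending only on $\theta$.*

The proof projects a minimal pendant pair to the line by a distance function. By Lemma 2.3, each level outside the range of $R$ is crossed by two cells or their exits, except near the two ends of the projection. A cell of diameter $D$, together with its exits, accounts for a length of at most $(1+\theta)D<2D$. This leaves a surplus. Condition (S3) shows that the surplus covers the deficit at the ends.

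In $\ell^1$ we can project to all coordinates at once, and there is no deficit.

**Proposition 3.2 (Bounding box).** *Suppose that $\iota:N\to\mathbb R^m$ satisfies (1) and that $\theta<1/\kappa$. For each small cell $G$, choose $p,q\in G$ with $d(p,q)=\operatorname{diam}G$, and take $T(G)=\{p',q'\}$. Then*
$$\Phi(G):=\sum_{j=1}^m\big(\max_G\iota_j-\min_G\iota_j\big)$$
*is an $\eta$-fit with $\eta=(1/\kappa-\theta)/2$.*

Only the finite set $N$ has to be embedded, and $\eta$ does not depend on $m$. Thus we never need the underlying set to have finite width. Both propositions are proved in Appendix A.2.

## 4. Application to the density problem

For a finite Borel measure $\mu$, let
$$\Theta_*(\mu,x):=\liminf_{r\to0}\frac{\mu(B(x,r))}{2r}.$$
Let $\overline\Theta(\mu,x)$ be the infimum of the numbers $a>0$ such that $\mu(A)\le a\operatorname{diam}A$ for all Borel sets $A\ni x$ of sufficiently small diameter. It is $+\infty$ if there is no such $a$.

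**Theorem 4.1 (Rectifiability of measures).** *Let $\mu$ be a finite Borel measure on a metric space $X$. Put $\sigma_0=\psi/2$, or $\sigma_0=\kappa/2$ if $X$ has $\ell^1$-distortion at most $\kappa$. Then the set*
$$S:=\{x:\ \overline\Theta(\mu,x)<\infty\ \text{ and }\ \Theta_*(\mu,x)>\sigma_0\,\overline\Theta(\mu,x)\}$$
*is covered, up to a $\mu$-null set, by countably many Lipschitz images of subsets of $[0,1]$.*

Theorems 1.1 and 1.2 follow by taking $\mu$ to be the restriction of $\mathcal H^1$ to $E$. See Appendix A.3.

**Example 4.2.** A data distribution in the sense of [16] is a probability measure on a Wasserstein space. Theorem 4.1 gives a local condition under which it is carried by countably many curves of measures. The constant $\psi/2$ applies over every base space. Over the real line, quantile functions embed the $p$-Wasserstein space isometrically in $L^p[0,1]$, so the constant $1/2$ applies when $1\le p\le2$.

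## 5. Discussion

We have reduced the density problem to the merging inequality (2), which concerns only finite metric spaces. For general spaces this gives
$$\tfrac12\le\sup_X\sigma(X)\le0.66235\ldots,$$
and the exact value is not determined here.

The loss in Theorem 1.1 occurs at one place, namely a cell at an end of the projection that contains two deep points $x$ and $u$. When $d(x,u)\le\theta D$, shallowness gives
$$e(x)+d(x,u)+e(u)\le(2\theta+\theta^2)D.$$
The proof of Proposition 3.1 needs only a bound by $sD$ with $s<\theta+1/\theta$. Comparing the two expressions gives the condition $\theta^2+\theta^3<1$, that is, $\theta<1/\psi$. A better estimate for this three-term sum would lower the threshold. Another natural question is for which $p>2$ one has $\sigma(L^p)=1/2$.

## References

[1] A. S. Besicovitch. On the fundamental geometrical properties of linearly measurable plane sets of points. *Math. Ann.* 98 (1928), 422–464.

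[2] A. S. Besicovitch. On the fundamental geometrical properties of linearly measurable plane sets of points (II). *Math. Ann.* 115 (1938), 296–329.

[3] J. Bretagnolle, D. Dacunha-Castelle and J.-L. Krivine. Lois stables et espaces $L^p$. *Ann. Inst. H. Poincaré B* 2 (1966), 231–259.

[4] C. De Lellis, F. Glaudo, A. Massaccesi and D. Vittone. Besicovitch's 1/2 problem and linear programming. arXiv:2404.17536.

[5] M. Deza and M. Laurent. *Geometry of Cuts and Metrics*. Springer, 1997.

[6] D. R. Dickinson. Study of extreme cases with respect to the densities of irregular linearly measurable plane sets of points. *Math. Ann.* 116 (1939), 358–373.

[7] H. M. Farag. On the 1/2-problem of Besicovitch: quasi-arcs do not contain sharp saw-teeth. *Rev. Mat. Iberoam.* 18 (2002), 17–40.

[8] H. Federer. *Geometric Measure Theory*. Springer, 1969.

[9] T. Hastie and W. Stuetzle. Principal curves. *J. Amer. Statist. Assoc.* 84 (1989), 502–516.

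[10] B. Kégl, A. Krzyżak, T. Linder and K. Zeger. Learning and design of principal curves. *IEEE Trans. Pattern Anal. Mach. Intell.* 22 (2000), 281–297.

[11] J. Lindenstrauss. On the extension of operators with a finite-dimensional range. *Illinois J. Math.* 8 (1964), 488–499.

[12] X. Y. Lu and D. Slepčev. Average-distance problem for parameterized curves. *ESAIM Control Optim. Calc. Var.* 22 (2016), 404–416.

[13] D. Preiss and J. Tišer. On Besicovitch's ½-problem. *J. London Math. Soc.* (2) 45 (1992), 279–287.

[14] A. Schechter. Unpublished Diplomarbeit, as reported in [4].

[15] Z. Wang and S. Zhao. Besicovitch's 1/2 problem in Hilbert spaces. arXiv:2612.46731.

[16] A. Warren, A. Afanassiev, F. Kobayashi, Y.-H. Kim and G. Schiebinger. Principal curves in metric spaces and the space of probability measures. arXiv:2505.04168.

## Appendix A. Deferred proofs

### A.1. Proofs for Section 2

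**Proof of Lemma 2.3.** (1) If the claim fails, there is $G_0\in\mathcal B$ such that all exits of the other members of $\mathcal B$ lie in $\bigcup\mathcal B$. Then $(\mathcal B\setminus\{G_0\},G_0)$ is a pendant pair with fewer cells, a contradiction.

(2) If $\mathcal A=\{G\}$, the exits of $G$ lie in $R$. Otherwise take $G_0\in\mathcal A\setminus\{G\}$. Let $\mathcal B$ consist of $G$ and the cells reachable from $G$ by arrows within $\mathcal A\setminus\{G_0\}$. If no member of $\mathcal B$ has an arrow to $R$, then $(\mathcal B,G_0)$ is a pendant pair with fewer cells, again a contradiction. ∎

**Proof of Proposition 2.5.** There are finitely many partitions, so a minimizer $\mathcal G$ exists.

*Step 1: no pendant pairs.* Suppose that $\mathcal G$ has a pendant pair, and take a minimal one, $(\mathcal A,R)$. By Lemma 2.3(2), we can choose for each $G\in\mathcal A$ the first arrow of a shortest chain to $R$. By (S1), this arrow is realized by an edge $xx'$ of length at most $\operatorname{diam}G$. These edges and the spanning trees of the cells connect $U$. Hence
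$$L(U)\le L(R)+\sum_{G\in\mathcal A}\big(L(G)+\operatorname{diam}G\big).$$
Together with (2), this shows that replacing $R$ and the members of $\mathcal A$ by $U$ lowers (3) by at least
$$(\eta-\beta)\sum_{G\in\mathcal A}\operatorname{diam}G>0.$$
This contradicts the minimality of $\mathcal G$.

*Step 2: every small cell leads to a large cell.* Suppose that no chain of arrows leads from a small cell $G$ to a large cell. Let $\mathcal B$ consist of $G$ and all cells reachable from it. Since $G$ has an exit, $\mathcal B$ has at least two members. Then $(\mathcal B\setminus\{G\},G)$ is a pendant pair, contrary to Step 1.

*Step 3: length.* Put $M=\sum_{G\in\mathcal G}L(G)$. Comparing $\mathcal G$ with $\mathcal V$ gives $\beta M\le(1+\beta)\sum_VL(V)$, so
$$M\le(1+2/\eta)\sum_VL(V).$$
For each small cell, add an edge realizing the first arrow of a shortest chain to a large cell. These edges have total length at most $\sum_G\operatorname{diam}G\le M$. There are at most $M/r_*$ large cells, and they can be joined by at most $M/r_*$ edges of length at most $\operatorname{diam}N$. Therefore $L(N)\le2M+(M/r_*)\operatorname{diam}N$. ∎

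**Proof of Lemma 2.6.** Since $c\theta>1$, we can choose $\tau,h>0$, depending only on $c$ and $\theta$, such that
$$c(\theta-2h)>1+2h+3\tau,\qquad c\theta^2>\theta+3\tau.\tag{6}$$
In particular, $c-\tau>1$. Choose $\varepsilon>0$ with $\varepsilon\le1/32$, $7\varepsilon\le h$ and $\varepsilon(1+\operatorname{diam}F)\le4r_0$.

*Step 1: the net.* Put $\rho(y)=\delta+\operatorname{dist}(y,K)$. Let $K_\delta$ be a maximal subset of $K$ whose points are at mutual distance at least $\delta$. Let $N=N_\delta$ be maximal among the sets with $K_\delta\subset N\subset F$ and
$$d(z,w)>\varepsilon\min\{\rho(z),\rho(w)\}\qquad\text{for distinct }z,w\in N.$$
These sets are finite because $F$ is totally bounded. Maximality of $K_\delta$ gives assertion (1). Maximality of $N$ gives a map $\pi:F\to N$ with
$$d(y,\pi(y))\le\varepsilon\rho(y).\tag{7}$$

Since $\rho$ is 1-Lipschitz, distinct points of $N$ satisfy
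$$d(z,w)>\frac{\varepsilon}{1+\varepsilon}\max\{\rho(z),\rho(w)\}.$$
Thus the balls $B(z,\varepsilon\rho(z)/4)$, $z\in N$, are disjoint. Their radii are at most $r_0$, so (4) yields
$$\sum_{z\in N}\rho(z)\le4\mu(X)/\varepsilon=:C.\tag{8}$$

*Step 2: Voronoi cells.* Assign each $z\in N$ to a nearest point $k\in K_\delta$. Let $V_k$ be the set of points assigned to $k$, and let $\mathcal V_\delta=\{V_k:k\in K_\delta\}$. We have $k\in V_k$, and $d(z,k)\le\rho(z)$ for $z\in V_k$. The star centred at $k$ is a spanning tree of $V_k$, so assertion (2) follows from (8).

We claim that
$$\operatorname{diam}V_k\ge\delta/4.\tag{9}$$
The set $A=F\cap B(k,\delta/3)$ has measure at least $(c-\tau)\delta/3\ge\delta/3$. By (5), its diameter is at least $\delta/3$. By (7), $\pi$ moves each point of $A$ by at most $4\varepsilon\delta/3\le\delta/24$. Hence $\pi(A)\subset N\cap B(k,\delta/2)\subset V_k$, and $\pi(A)$ has diameter at least $\delta/3-\delta/12$. This proves (9).

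*Step 3: two disjoint balls.* Let $G$ be a small cell of diameter $D$, and choose $k\in G\cap K_\delta$. By (9), $0<\delta\le4D$. Put
$$F_G=\{y\in F:d(y,k)\le2D\}.$$
We use the depth $e(y)=\operatorname{dist}(y,N\setminus G)$ for all $y\in X$.

Let $y_1,y_2\in F_G$ and $s_1,s_2\in[0,D]$, not both zero, be such that the balls $B(y_i,s_i)$ are disjoint. A ball of radius zero is empty. Put
$$A=F\cap\big(B(y_1,s_1)\cup B(y_2,s_2)\big).$$
Both balls lie in $B(k,3D)$, where $3D\le r_1<r_0/2$. By (5), (4) and the definition of $K$,
$$\operatorname{diam}A\ge\mu(A)\ge c(s_1+s_2)-3\tau D.\tag{10}$$

Suppose in addition that $s_i\le(e(y_i)-hD)_+$ for $i=1,2$. Each $a\in A$ has $\rho(a)\le\delta+3D\le7D$, so $d(a,\pi(a))\le hD$. If $a\in B(y_i,s_i)$, it follows that $d(y_i,\pi(a))<e(y_i)$, and hence $\pi(a)\in G$. Thus $\operatorname{diam}A\le(1+2h)D$. By (10) and (6),
$$s_1+s_2<(\theta-2h)D.\tag{11}$$

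*Step 4: (S1) and (S2).* If some $y\in F_G$ had $e(y)>\theta D$, then $y_1=y_2=y$, $s_1=(\theta-2h)D$ and $s_2=0$ would contradict (11). This proves (S1), and shows that $G\ne N$.

Next suppose that $y_1,y_2\in F_G$ satisfy $d(y_1,y_2)>\theta D$ and $e(y_1)+e(y_2)>\theta D$. Then we can choose $0\le s_i\le(e(y_i)-hD)_+$ with $s_1+s_2=(\theta-2h)D$. The two balls are disjoint, so this also contradicts (11). Thus (S2) holds for all pairs in $F_G$, and in particular for pairs in $G$.

*Step 5: (S3).* Suppose that $x,u\in G$ satisfy $d(x,u)>\theta^2D$ and $e(x)+e(u)>(\theta+\theta^2)D$. By (S1), both depths exceed $\theta^2D\ge\theta D/2$. We can therefore choose
$$0\le s_1\le e(x)-\theta D/2,\qquad0\le s_2\le e(u)-\theta D/2,\qquad s_1+s_2=\theta^2D.$$
The balls $B(x,s_1)$ and $B(u,s_2)$ are disjoint. The corresponding set $A$ lies in $F_G$, and each of its points has depth greater than $\theta D/2$, because $e$ is 1-Lipschitz. By (10) and (6),
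$$\operatorname{diam}A\ge(c\theta^2-3\tau)D>\theta D.$$
So $A$ contains two points at distance greater than $\theta D$ whose depths sum to more than $\theta D$. This contradicts Step 4, and proves assertion (3). ∎

**Proof of Theorem 2.7.** By Proposition 2.5 and Lemma 2.6, $L(N_\delta)\le C'$ with $C'$ independent of $\delta$. Traversing a minimal spanning tree twice gives a walk of length at most $2C'$ through all of $N_\delta$.

Embed $X$ isometrically in a Banach space, interpolate the walk by segments, and parametrize it at constant speed on $[0,1]$. The resulting curves $\gamma^\delta$ are $2C'$-Lipschitz. They lie in the closed convex hull of $F$, which is compact because $F$ is totally bounded. By the Arzelà–Ascoli theorem, they converge uniformly along some sequence $\delta\to0$ to a Lipschitz curve $\gamma$.

Every point of $K$ is within $\delta$ of the range of $\gamma^\delta$, and the range of $\gamma$ is closed. Hence $K\subset\gamma([0,1])$, and $K$ is the image of $\gamma^{-1}(K)$ under $\gamma$. ∎

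### A.2. Proofs for Section 3

**Proof of Proposition 3.1.** We have $0\le\operatorname{diam}\le L$, so it remains to prove (2). The hypothesis $\theta^2+\theta^3<1$ is equivalent to $\theta+\theta^3/(1+\theta)<1$. We can therefore choose $\lambda\in(1/2,1/(1+\theta))$ so close to $1/(1+\theta)$ that
$$b:=\max\big\{\lambda(1+\theta),\ \ \lambda+(1-\lambda)\theta,\ \ 1-\lambda+\lambda\theta,\ \ \theta+(1-\lambda)\theta^2\big\}<1.\tag{12}$$
Put $\eta=\min\{1-b,(1-\theta)/5\}$. Fix a minimal pendant pair $(\mathcal A,R)$, and write $D_G=\operatorname{diam}G$. We must show that
$$\operatorname{diam}U\le D_R+(1-\eta)\sum_{G\in\mathcal A}D_G.\tag{13}$$

*Step 1: counting level crossings.* Let $f:U\to[0,\infty)$ be 1-Lipschitz and vanish on $R$. For $G\in\mathcal A$, put
$$m_G=\max_Gf,\qquad\ell_G(f)=\big(m_G-\min_{T(G)}f\big)_+,\qquad J_G=[m_G-\ell_G(f),\,m_G).$$
Note that $\ell_G(f)\le m_G$.

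Suppose that $f\not\equiv0$. Choose a point $z$ at which $f$ is maximal, and call it the *peak*. Let $G_z\in\mathcal A$ be its cell, and put $e_*=\min\{e(z),\ell_{G_z}(f)\}$. Define charges
$$w_G(f)=\begin{cases}\lambda\,\ell_G(f),&G\ne G_z,\\(1-\lambda)\,\ell_G(f)+\lambda e_*,&G=G_z.\end{cases}$$
If $f\equiv0$, all charges are zero. In either case, $w_G(f)=0$ when $f$ vanishes on $G$. We claim that
$$\max_Uf\le\sum_{G\in\mathcal A}w_G(f).\tag{14}$$

Fix $s\in[0,f(z))$, and let $\mathcal B=\{G\in\mathcal A:m_G>s\}$. This family contains $G_z$. On $U\setminus\bigcup\mathcal B$ we have $f\le s$. So if $G\in\mathcal B$ has an exit outside $\bigcup\mathcal B$, then $s\in J_G$.

If $|\mathcal B|\ge2$, Lemma 2.3(1) shows that $s$ lies in at least two of the intervals $J_G$. If $\mathcal B=\{G_z\}$, then $s\in J_{G_z}$ and $f(z)-e(z)\le f(z')\le s$, so that $s\ge f(z)-e_*$. Since $\lambda\ge1/2$, in both cases
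$$1\le\lambda\sum_{G\ne G_z}\mathbf 1_{J_G}(s)+(1-\lambda)\mathbf 1_{J_{G_z}}(s)+\lambda\mathbf 1_{\{s\ge f(z)-e_*\}}.$$
Integrating over $s\in[0,f(z))$ gives (14).

*Step 2: a diametral pair in one cell.* Choose $x,y\in U$ with $d(x,y)=\operatorname{diam}U$. If both lie in $R$, then (13) is clear. Suppose that both lie in one cell $G_0\in\mathcal A$, and put
$$Q=D_R+\sum_{G\in\mathcal A\setminus\{G_0\}}D_G.$$
By Lemma 2.3(2), each cell of $\mathcal A\setminus\{G_0\}$ is joined to $R$ by a chain that avoids $G_0$ and repeats no cell. Crossing a cell $G$ of the chain and following its arrow takes length at most $2D_G$. Hence $\operatorname{diam}(U\setminus G_0)\le4Q$.

By (S2), the exits $x',y'\in U\setminus G_0$ satisfy $d(x',y')\ge(1-\theta)D_{G_0}$. It follows that
$$\sum_{G\in\mathcal A}D_G\le D_{G_0}+Q\le\frac{5Q}{1-\theta}.$$
Since $\operatorname{diam}U=D_{G_0}=D_R+\sum_{G\in\mathcal A}D_G-Q$, we obtain (13).

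*Step 3: a diametral pair in different cells.* Now suppose that $x$ and $y$ lie in different cells. Put
$$\varphi=d(x,\cdot),\qquad\alpha=\min_R\varphi,\qquad\omega=\max_R\varphi,\qquad f=(\alpha-\varphi)_+,\qquad g=(\varphi-\omega)_+ .$$
The functions $f$ and $g$ are 1-Lipschitz and vanish on $R$. They attain their maxima on $U$ at $x$ and $y$, respectively. We take these points as the peaks whenever the functions are nonzero, so no cell contains the peaks of both. Since $\omega-\alpha\le D_R$, inequality (14) gives
$$\operatorname{diam}U\le f(x)+D_R+g(y)\le D_R+\sum_{G\in\mathcal A}\big(w_G(f)+w_G(g)\big).$$
To prove (13), it is now enough to show that
$$w_G(f)+w_G(g)\le bD_G\qquad(G\in\mathcal A).\tag{15}$$

*Step 4: bounding the charges.* Fix $G\in\mathcal A$, and rescale so that $D_G=1$.

Suppose first that neither $f$ nor $g$ vanishes identically on $G$. If $v,u\in G$ maximize $f$ and $g$ on $G$, respectively, then
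$$\ell_G(f)+\ell_G(g)\le f(v)+g(u)\le\varphi(u)-\varphi(v)\le1.$$
A peak charge with interval length $\ell$ satisfies
$$(1-\lambda)\ell+\lambda e_*=(1-\lambda)(\ell-e_*)+e_*\le\lambda\ell+(1-\lambda)e_*,$$
and $e_*\le\theta$ by (S1). At most one of the two charges is a peak charge. Their sum is therefore at most $\lambda+(1-\lambda)\theta\le b$.

Otherwise one of the two functions vanishes on $G$ and has zero charge. We treat the case where this is $g$; the other case is identical. Let $v$ maximize $f$ on $G$, and take $v$ to be the peak if $G$ contains it. Choose $u\in G$ so that $u'$ minimizes $f$ on $T(G)$. Then
$$\ell_G(f)\le d(v,u)+e(u).$$
If $G$ does not contain the peak, then $w_G(f)\le\lambda(1+\theta)\le b$. If it does, then
$$w_G(f)\le(1-\lambda)\big(d(v,u)+e(u)\big)+\lambda e(v).\tag{16}$$
There are two possibilities.

- If $d(v,u)>\theta$, then $e(v)+e(u)\le\theta$ by (S2). As $1-\lambda\le\lambda$, the right side of (16) is at most $1-\lambda+\lambda\theta\le b$.
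- If $d(v,u)\le\theta$, then
$$e(v)+d(v,u)+e(u)\le2\theta+\theta^2.$$
This follows from (S1) when $d(v,u)\le\theta^2$, and from (S3) when $d(v,u)>\theta^2$. The right side of (16) is then at most
$$(1-\lambda)(2\theta+\theta^2)+(2\lambda-1)e(v)\le\theta+(1-\lambda)\theta^2\le b.$$

This proves (15), and hence (13). ∎

**Proof of Proposition 3.2.** The oscillation of a coordinate on $G$ is at most its total variation along the edges of a spanning tree. Summing over coordinates and using (1) gives $0\le\Phi\le L$.

Fix a minimal pendant pair $(\mathcal A,R)$, a coordinate $f=\iota_j$, and a level $s\notin f(N)$. For $Y\subset N$, let $\chi(Y)=1$ if $f$ takes values on both sides of $s$ on $Y$, and let $\chi(Y)=0$ otherwise. For $G\in\mathcal A$, with its chosen points $p$ and $q$, put
$$n_G=2\chi(G)-\chi(\{p,q\})+\chi(\{p,p'\})+\chi(\{q,q'\}).$$
This integer has three properties:

- $n_G\ge0$;
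- $n_G\ge1$ whenever $\chi(G\cup\{p',q'\})=1$;
- $n_G$ has the same parity as $\chi(\{p',q'\})$.

We claim that
$$2\chi(U)\le2\chi(R)+\sum_{G\in\mathcal A}n_G.\tag{17}$$
Only the case $\chi(U)=1$, $\chi(R)=0$ needs proof. By symmetry, assume that $f<s$ on $R$. Let $\mathcal B$ be the nonempty family of cells of $\mathcal A$ that meet $\{f>s\}$. Then $f<s$ on $U\setminus\bigcup\mathcal B$.

If $|\mathcal B|\ge2$, Lemma 2.3(1) gives two cells with $n_G\ge1$. If $\mathcal B=\{G\}$, both exits of $G$ lie in $\{f<s\}$, so $n_G$ is positive and even. This proves (17).

Integrating (17) in $s$ and summing over the coordinates, we obtain
$$2\Phi(U)\le2\Phi(R)+\sum_{G\in\mathcal A}\Big(2\Phi(G)-\|\iota(p)-\iota(q)\|_1+\|\iota(p)-\iota(p')\|_1+\|\iota(q)-\iota(q')\|_1\Big).$$
By (1), the first norm is at least $\operatorname{diam}G/\kappa$. By (1) and (S2), the other two sum to at most $\theta\operatorname{diam}G$. This is (2) with $\eta=(1/\kappa-\theta)/2$. ∎

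### A.3. Proofs for Section 4

**Proof of Theorem 4.1.** We may assume that $1\le2\sigma_0<2$, because for $\kappa\ge2$ the statement with $\sigma_0=\psi/2$ is stronger.

*Step 1: reduction to uniform bounds.* For $x\in S$, choose rational numbers $a>\overline\Theta(\mu,x)$ and $c>2\sigma_0$ with $ca<2\Theta_*(\mu,x)$. Then $x\in F(\mu/a,c,r_0)$ for some rational $r_0>0$. There are countably many such sets. After rescaling $\mu$, it therefore suffices to treat a single set $F=F(\mu,c,r_0)$ with $c>2\sigma_0$.

*Step 2: curves.* Choose $\theta\in[1/2,1)$ with $1/c<\theta<1/(2\sigma_0)$, and let $\tau$ be given by Lemma 2.6. If $\sigma_0=\psi/2$, then
$$\theta^2+\theta^3<\psi^{-2}+\psi^{-3}=1,$$
and Proposition 3.1 applies to every discretization. If $\sigma_0=\kappa/2$, Proposition 3.2 applies instead. In both cases $\eta$ is independent of $\delta$. By Theorem 2.7, each set $K(\tau,1/j)$ with integer $j>2/r_0$ is a Lipschitz image of a subset of $[0,1]$.

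*Step 3: the remainder is null.* Let $Z$ be the set of points of $F$ that lie in none of these sets, and fix $0<\zeta<r_0/10$. Each $x\in Z$ is the centre of a ball of radius $r<\zeta$ with $\mu(B(x,r)\setminus F)>\tau r$.

By the $5r$-covering lemma, there is a disjoint family of such balls $B(x_i,t_i)$ with $Z\subset\bigcup_iB(x_i,5t_i)$. The family is countable because $\mu$ is finite. By (5), the outer measure of $Z$ is at most
$$\sum_i10t_i\le\frac{10}\tau\sum_i\mu(B(x_i,t_i)\setminus F)\le\frac{10}\tau\,\mu\big(\{y:0<\operatorname{dist}(y,F)<\zeta\}\big),$$
where the last inequality uses that $F$ is closed. The right side tends to zero as $\zeta\to0$. ∎

**Proof of Theorems 1.1 and 1.2.** Let $E$ be a Borel set with $\mathcal H^1(E)<\infty$, and let $\mu(A)=\mathcal H^1(A\cap E)$. The upper density theorem for Hausdorff measure in metric spaces [8, 2.10.18] states that $\overline\Theta(\mu,x)\le1$ for $\mathcal H^1$-almost every $x\in E$. Thus almost every $x\in E$ with $\Theta_*(E,x)>\sigma_0$ belongs to the set $S$ of Theorem 4.1. This gives $\sigma(X)\le\sigma_0$.

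The spaces $L^p$ with $1\le p\le2$ embed isometrically in an $L^1$ space [3], and so does every two-dimensional normed space [11]. Every finite subset of an $L^1$ space embeds isometrically in some $\ell_1^m$ [5, Chapter 4]. All these spaces therefore satisfy (1) with $\kappa=1$.

Finally, the span of two independent standard Gaussian variables is an isometric copy of the Euclidean plane in $L^p[0,1]$. The plane contains a purely unrectifiable set of positive finite length with lower density $1/2$ almost everywhere [6]. Hence $\sigma(L^p[0,1])\ge1/2$. ∎
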